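# Archie's law and quantitative homogenisation for random media with holes on all scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study conduction in Mandelbrot's fractal percolation, a random medium whose insulating holes occur on every scale and may touch. In every dimension $d\ge2$, and for every retention probability close to one, we prove Archie's law: the effective conductivity is asymptotic to $c\varphi^m$, where $\varphi$ is the conducting volume fraction and $m>1$. After division by the effective conductivity, the energies and currents of boundary value problems converge almost surely to a non-trivial random limit carried by the fractal. Homogenisation holds at an algebraic rate which is uniform in the number of generations of holes.

**2020 MSC classes:** primary 35B27, 35J70; secondary 28A80, 60K35, 74Q05.

## 1 Introduction

Quantitative homogenisation of a perforated medium usually rests on a comparison with the medium without holes. Bella, Capoferri, Cherdantsev and Velčić [12] assume that the holes are bounded and that each lies at a distance from all others proportional to its own diameter. This provides a uniformly bounded extension operator, from which they derive estimates on the regularity radius and the corrector. Such estimates are an input for the double-porosity model [13]. Separation is not needed for supercritical percolation [4], but there the holes are built from cubes of a single size.

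Many porous materials lie outside this picture. Their insulating grains span a wide range of sizes, and each size takes up a fixed proportion of the remaining space. As the range widens, the conducting volume fraction $\varphi$ and the effective conductivity $\sigma$ both tend to zero, so no extension operator is uniformly bounded. For brine-filled rocks, Archie [1] observed that $\sigma\approx c\varphi^m$ with $m>1$. Sen, Scala and Cohen [19] explained this by a self-similar model in which each generation of grains sees the finer ones as a homogeneous medium. Schemes of that kind are rigorous when the ratios of consecutive scales tend to infinity [7, 18]. See [20] for uniformly elliptic equations with infinitely many scales.

When the ratio of scales is fixed, consecutive generations interact. For deterministic Sierpiński carpets this is overcome by reflection symmetry [9, 11], and uniformly elliptic random weights on such carpets are treated in [14]. Randomly placed holes destroy the symmetry. Nor does it suffice to homogenise beyond a length polynomial in the contrast [5], because new holes appear long before that length is reached.

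The closest work is that of Armstrong, Bou-Rabee and Kuusi [2, 3], who iterate homogenisation across scales at weak disorder. In [3] they construct the scaling limit of a diffusion whose coefficient is the exponential of a log-correlated field. That coefficient is positive, and each new scale multiplies it by a smooth factor. For $d\ge3$ they obtain upper and lower power laws for the effective coefficient. The algebraic homogenisation rate in their Theorem B has constants depending on the number of scales.

Here we treat Mandelbrot's fractal percolation, where the coefficient vanishes and the conducting set has cut-off pieces of all sizes. We obtain exact asymptotics of the effective conductivity, an almost sure scaling limit with a rate, and a homogenisation rate uniform in the number of scales. We know of no earlier proof of Archie's law in dimension $d\ge3$ for randomly placed holes without scale separation. The retention probability must be close to one, and our exponents are not explicit. The limit is described through energies and currents; we do not construct a diffusion.

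The proof rests on the following idea. Give the newest generation of holes conductivity $t$, and lower $t$ from $1$ to $0$. The logarithmic derivative of any minimal energy is the share of that energy stored in the new holes. We show that this share is deterministic, up to an exponentially small error, whatever the larger holes and the boundary data. One more generation therefore multiplies all energies by almost the same number.

To prove this we need cut-off functions and local averages adapted to the medium on every scale. We construct them by an induction in the spirit of [2, 3], with good and bad cubes as in [15] and coarsened functions as in [4]. Condition (G1) below is related to the cut-off Sobolev inequality of [10]. The induction step uses the subadditive quantity of [16, 6], the blow-up method of [17], and compactness as in [8].

### Structure of the paper

Section 2 defines the model and Section 3 states the results. Section 4 proves a series of intermediate statements and ends with the proofs of the theorems. Appendix A compares weakly conducting holes with insulating ones.

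### List of notation

| Symbol | Description |
|---|---|
| $\mathcal M_{i,n}$ | matrix left by the holes of generations $i+1,\dots,n$ |
| $F_{i,n}$, $J_{i,n}$, $\sigma_n$ | minimal energy, current, effective conductivity |
| $z^+$ | union of the $3^d$ cells meeting the cell $z$ |
| $s,\psi_y,\mu_z$ | a frame (Definition 4.1) |
| $\Vert u\Vert_z$, $[u]_A$ | normalised energies of traces |
| $W_z(\theta)$ | equidistribution error (4.12) |

## 2 Statement of the problem

### 2.1 Geometric and probabilistic setting

Fix integers $d\ge2$, $N\ge2$ and a number $p\in(0,1)$. The cubes of *generation* $n$ are $N^{-n}(x+[0,1]^d)$, $x\in\mathbb Z^d$. Every cube of generation $n\ge1$ is independently declared a *hole* with probability $1-p$.

For $0\le i\le n$, let $\mathcal M_{i,n}$ be the union of the cubes of generation $n$ contained in no hole of generation $i+1,\dots,n$. The volume fraction of $\mathcal M_{0,n}$ is $\varphi_n=p^n$. The Lebesgue null set $\bigcap_n\mathcal M_{0,n}$ is Mandelbrot's fractal percolation.

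For a finite union $A$ of cubes we put $H(A)=H^1(\operatorname{int}A)$. Its elements are $H^1$ in each cube and have matching traces on common faces. Thus no current passes through edges or corners, and connectedness always refers to adjacency across faces.

### 2.2 Mathematical model

Let the *sample* $D$ and the *electrodes* $E$ be finite unions of cubes of some generation $i_0$, with disjoint interiors. Let $\Gamma$ be the union of their common faces. For $g\in W^{1,\infty}(\mathbb R^d;\mathbb R^d)$ put
$$F_{i,n}(g)=\min\Big\{\int_{D\cap\mathcal M_{i,n}}|g+\nabla v|^2:\ v\in H(D\cap\mathcal M_{i,n}),\ v=0\text{ on }\Gamma\Big\}.$$
The *current* $J_{i,n}(g)=\mathbf 1_{D\cap\mathcal M_{i,n}}(g+\nabla v)$ does not depend on the choice of minimiser. We write $F_{\rm hom}=F_{i,i}$ and $J_{\rm hom}=J_{i,i}$ for the problem without holes.

**Example 1.** For smooth $f$ and $g=\nabla f$, the function $f+v$ is harmonic, equals $f$ on $\Gamma$, and satisfies Neumann conditions elsewhere.

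**Example 2.** Suppose that $E$ is the union of two disjoint electrodes, on which $f$ equals $0$ and $1$ respectively. We call this a *condenser*. Then $F_{i,n}$ is its conductance, which is positive exactly when $D\cap\mathcal M_{i,n}$ connects the electrodes.

**Example 3.** The *unit condenser* has $D=[0,1]^d$ and electrodes $D\pm e_1$. It defines the effective conductivity of $\mathcal M_{0,n}$ by
$$\sigma_n=\lim_{i\to\infty}\mathbb E F_{i,i+n}.$$
Indeed, after dilation by $N^i$, this is the normalised conductance of a large cube in $\mathcal M_{0,n}$. The existence of the limit is part of our proof.

## 3 Main results

There are $p_0=p_0(d,N)<1$ and $\beta=\beta(d,N)>0$ such that the following statements hold for all $p\in[p_0,1)$.

**Theorem 3.1 (Archie's law).** *There are $c_*>0$ and $m$, depending on $d,N,p$, such that*
$$\sigma_n=c_*\,\varphi_n^{\,m}\,\big(1+O(N^{-\beta n})\big).$$
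*Moreover $m\ge1+c_d$, where $c_d>0$ depends only on $d$.*

Put $\hat F_{i,n}=F_{i,n}/\sigma_{n-i}$ and $\hat J_{i,n}=J_{i,n}/\sigma_{n-i}$. The next estimate is the central one.

**Theorem 3.2.** *If $\|g\|_{W^{1,\infty}}\le1$, then for all $0\le i\le n$,*
$$\|\hat F_{i,n+1}-\hat F_{i,n}\|_{L^2(\Omega)}+\|\hat J_{i,n+1}-\hat J_{i,n}\|_{L^2(\Omega;H^{-d-1}(\mathbb R^d))}\le C(d,N,D,E)\,N^{-\beta n}.$$

Summing over $n$ gives two consequences.

**Corollary 3.3.** *Let $\|g\|_{W^{1,\infty}}\le1$.*

*(a) (Scaling limit.) As $n\to\infty$, $\hat F_{i,n}$ and $\hat J_{i,n}$ converge almost surely, and at rate $N^{-\beta n}$ in the norms above. The limit $\hat J_{i,\infty}$ is supported in $\bigcap_n\mathcal M_{i,n}$.*

*(b) (Uniform homogenisation.) With $\varepsilon=N^{-i}$,*
$$\sup_{i\le n\le\infty}\Big(\|\hat F_{i,n}-F_{\rm hom}\|_{L^2(\Omega)}+\|\hat J_{i,n}-J_{\rm hom}\|_{L^2(\Omega;H^{-d-1})}\Big)\le C\varepsilon^\beta .$$

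The limit conducts whenever the geometry allows it to.

**Theorem 3.4.** *For every condenser, almost surely, $\hat F_{0,\infty}>0$ if and only if $D\cap\mathcal M_{0,n}$ connects the electrodes for every $n$. If $D$ connects the electrodes, this event has probability strictly between $0$ and $1$.*

## 4 Proof of the main results

### 4.1 Soft holes and frames

We dilate space so that generation $n$ has unit size, and give the holes of generation $n+1$ conductivity $t$. Precisely, fix $t\in[0,1]$ and $j\in\{0,1,\dots,\infty\}$. Mark each grid cube of side $N^l$, $-1\le l<j$, independently with probability $1-p$. Let $S$ be the union of the marked cubes of side $1/N$.

Let $L=N^h$ be large, and set
$$\delta=e^{-\sqrt L},\qquad q=L^{1/4}.$$
We assume throughout that $1-p\le\delta^2$.

For $k\ge0$, let $a_k$ equal $0$ on the marked cubes with side in $[1,L^k)$, $t$ on the rest of $S$, and $1$ elsewhere. A *$k$-cell* is a grid cube of side $L^k$. Its *data* are the marks of its proper subcubes. The data of different $k$-cells are i.i.d. and determine $a_k$ in them. When $k$ is fixed we simply say *cell*. We identify cells with their centres, in units of $L^k$, and measure distances in the maximum norm.

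A *function on* a union of cells $A$ is an element of $H(A\cap\{a_k>0\})$. Its energy is $\mathcal E_A(u)=\int_Aa_k|\nabla u|^2$. If $A$ is a cube, $u^A$ denotes the function of least energy with the same trace on $\partial A$. On components with no face on $\partial A$, we let $u^A$ be the mean of $u$. The map $u\mapsto u^A$ is linear, positive and idempotent, and it fixes constants.

**Definition 4.1.** A *frame* at level $k$ consists of:

- a deterministic number $s>0$;
- Lipschitz functions $\psi_y\ge0$, indexed by cells and supported in $y^+$, with $\sum_y\psi_y=1$;
- positive linear functionals $\mu_z$ on the functions on $z$.

We require that $\mu_z$ depend only on the data in $z$, and $\psi_y|_z$ only on the data in $z^+$. Both must be equivariant under the symmetries of the grid of cells.

Put $\|u\|_z^2=s^{-1}\mathcal E_z(u^z)$. This Hilbert seminorm depends only on the trace of $u$. A cell $z$ is *good* if $\mu_z1=1$ and
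$$\|\psi_yu\|_z\le\Lambda(\|u\|_z+|\mu_zu|)\quad\text{for all $y$ and all functions $u$ on }z,\tag{G1}$$
$$|\mu_zu-\mu_{z'}u|\le\Lambda(\|u\|_z+\|u\|_{z'})\quad\text{for all face-neighbours $z'$ and all $u$ on }z\cup z'.\tag{G2}$$
Otherwise it is *bad*. Goodness depends only on the data in $z^+$.

Until Section 4.5, constants $c,C$ depend only on $d$ and $\Lambda$, whereas $C_d$ does not depend on $\Lambda$. We shall take $\Lambda=\Lambda(d)$ larger than finitely many constants $C_d$.

For a real function $f$ on the set of cells, put $If=\sum_yf(y)\psi_y$. On a good cell, (G1) and the positivity of $\mu_z$ give
$$\begin{aligned}\|(If-f(z))u\|_z&\le C\operatorname{osc}_{z^+}f\,(\|u\|_z+|\mu_zu|),\\ \|If\|_z+|\mu_z(If)-f(z)|&\le C\operatorname{osc}_{z^+}f.\end{aligned}\tag{4.1}$$

We shall repeatedly use the discrete Rellich theorem. Step functions on a rectangular box, with mesh tending to zero and with bounded means and discrete Dirichlet integrals, are precompact in $L^2$. Every limit is in $H^1$, and the difference quotients converge weakly to its gradient.

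### 4.2 Homogenisation on a bounded number of cells

We first show that a medium with a frame homogenises after a number of cells which does not depend on $k$.

A *box* $B$ is a cube made of $\ell^d$ cells. It is *clean* if all cells within distance $10$ of it are good. For clean $B$ and $\xi\in\mathbb R^d$, put
$$P_\xi=I(y\mapsto\xi\cdot y),\qquad \phi_{B,\xi}=P_\xi^B-P_\xi,\qquad \xi\cdot A_B\xi=\ell^{-d}\sum_{z\subset B}\|P_\xi^B\|_z^2 .$$
We extend $\phi_{B,\xi}$ by zero, and set $A_B=0$ if $B$ is not clean. The function $P_\xi^B$ minimises the last sum among functions with its trace.

For clean $B$ we have
$$A_B\le C,\qquad \ell^{-d}\sum_{z\subset B}\big(\|\phi_{B,\xi}\|_z^2+\ell^{-2}|\mu_z\phi_{B,\xi}|^2\big)\le C|\xi|^2,\qquad A_B\ge c\ \text{ if }\ell\ge C.\tag{4.2}$$
The energy bounds follow from (4.1). The other two follow by summing (G2) along rows of cells which start and end just outside $B$. At such end cells, $\mu_z\phi_{B,\xi}=0$ and $\mu_zP_\xi=\xi\cdot z+O(|\xi|)$.

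Let $D_Bu$ be the vector with components $\ell^{-d}\sum(\mu_{z+e_l}u-\mu_zu)$, summed over pairs of cells in $B$. Given $\bar a$ and $\eta$, we call $B$ *regular* if it is clean, $A_B\le\bar a+\eta$, and
$$\ell^{-d}\sum_{z\subset B}\|u\|_z^2\ge(\bar a-\eta)|D_Bu|^2\quad\text{for all functions $u$ on }B.\tag{4.3}$$

**Lemma 4.2.** *For every $\eta>0$ there is $\ell_\eta$, depending only on $d,\Lambda,\eta$, with the following property. For every frame with $\mathbb P(z\text{ is bad})\le1/\ell_\eta$, there are $\ell\in[1/\eta,\ell_\eta]$ and $\bar a\in[c,C]$ such that a box of side $\ell$ is regular with probability at least $1-\eta$.*

*Proof.* Otherwise there are frames, indexed by $\nu\to\infty$, with $\mathbb P(z\text{ is bad})\le1/\nu$, for which no $\ell\in[1/\eta,\nu]$ works. By symmetry $\mathbb EA_B$ is scalar. Along a subsequence it converges to some $\bar a_\ell$ for every dyadic $\ell$.

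Tile $B$ by boxes $B'$ of side $\ell'$, and let $X$ be the average of the $A_{B'}$. Gluing minimisers gives $A_B\le X$. Hence $\bar a_\ell$ decreases to a limit $\bar a$. It lies in $[c,C]$, since a box of fixed side is clean with probability tending to one.

The $A_{B'}$ are bounded and finitely dependent, so $\mathbb E|X-\mathbb EX|\le C(\ell'/\ell)^{d/2}$. Also $\mathbb E|X-A_B|\le\operatorname{tr}\mathbb E(X-A_B)$. Therefore
$$\lim_{\ell\to\infty}\limsup_{\nu\to\infty}\mathbb E|A_B-\bar a|=0.\tag{4.4}$$

We claim that the following holds for some $K$. If $\ell\ge K^2$, $B$ is clean, and $|A_{B'}-\bar a|\le1/K$ for all dyadic boxes $B'\subset B$ of side at least $\ell/K$, then $B$ is regular. By (4.4), these hypotheses have probability at least $1-\eta$ for some large fixed $\ell$ and all large $\nu$. So the claim gives a contradiction.

If the claim fails, there are examples with $K\to\infty$ and functions $u$ such that
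$$|D_Bu|=1,\qquad \ell^{-d}\sum_z\|u\|_z^2\le\bar a-\eta.$$
Rescale $B$ to the unit cube. By (G2), after subtracting constants and passing to a subsequence, the step functions $\ell^{-1}\mu_zu$ converge in $L^2$ to some $U\in H^1$ with $|\int\nabla U|=1$.

Let $Q$ be a dyadic cube of side $r$, corresponding to a box $B'$. Let $P$ be the affine function with the same mean and the same mean gradient $\xi$ as $U$ on $Q$. Choose $\chi\in C_c^\infty(\operatorname{int}Q;[0,1])$ which equals $1$ outside a layer of width $\tau r$ and has $|\nabla\chi|\le C/(\tau r)$. With $\tilde P=I(\ell P(\cdot/\ell))$, the function
$$\tilde P+I(\chi(\cdot/\ell))\,(u-\tilde P)$$
is a competitor for $A_{B'}$, up to a constant. By (4.1),
$$(\bar a|Q|)^{1/2}|\xi|\le\Big(\ell^{-d}\sum_{z\subset B'}\|u\|_z^2\Big)^{1/2}+C(\tau|Q|)^{1/2}|\xi|+\frac C{\tau r}\|U-P\|_{L^2(Q)}+o(1).$$
Apply Poincaré's inequality and take $\ell^2$ norms over $Q$. If $\Pi_r$ denotes averaging over the cubes $Q$, we obtain
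$$\bar a^{1/2}\|\Pi_r\nabla U\|_2\le(\bar a-\eta)^{1/2}+C\tau^{1/2}\|\nabla U\|_2+C\tau^{-1}\|\nabla U-\Pi_r\nabla U\|_2 .$$
The left side is at least $\bar a^{1/2}$. Letting $r\to0$ and then $\tau\to0$ gives a contradiction. ∎

### 4.3 From one level to the next

Suppose we are given a frame at level $k$ such that
$$\mathbb P(z\text{ is bad})\le\delta.\tag{4.5}$$
Let $\eta=\eta(L)$ tend to zero so slowly that $\ell_\eta\le\log L$. Take $\ell$ and $\bar a$ from Lemma 4.2, and tile space by a grid of boxes of side $\ell$.

We call the $(k+1)$-cells *blocks*, and the marked cubes with side in $[L^k,L^{k+1})$ *new holes*. A block $Z$ is *typical* if:

- (T1) $Z^+$ contains no new hole;
- (T2) the bad cells within distance $10$ of $Z^+$ form a set of diameter at most $4$;
- (T3) a fraction at most $3\eta$ of the boxes meeting $Z^+$ are irregular.

For large $L$ and every cell $z\subset Z$,
$$\mathbb P(Z\text{ atypical})\le CL^{2d}\delta^2\le\delta,\qquad \mathbb P(Z\text{ atypical}\mid\text{data in }z^+)\le CL^d\delta.\tag{4.6}$$
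Indeed, (T1) is independent of the data of the cells, and fails with probability at most $CL^d\delta^2$. Goodness of two cells at distance at least $3$ is independent. If (T2) fails, two such cells are bad, and some cell at distance at least $3$ from $z$ is bad. Finally, the boxes split into $2^d$ independent families. By Hoeffding's inequality, (T3) fails with probability at most $C\exp(-c\eta^2(L/\ell)^d)\le\delta^2$. The conditioning affects only boundedly many boxes.

**Flattened functions.** Let $\pi(y)$ be the barycentre of the bad cells within distance $5$ of $y$, and put $\pi(y)=y$ if there are none. For a smooth function $\chi$ of the macroscopic variable $x=z/L$, set
$$\chi_z=\chi(\pi(z)/L),\qquad\hat\chi=\sum_y\chi_y\psi_y.$$

Let $Z$ be typical. The *patch* is the smallest rectangle of cells containing the bad cells in (T2). If $z\subset Z^+$ lies in the patch, then $\pi$ is constant on $z^+$, so $\hat\chi=\chi_z$ on $z$. All other cells of $Z^+$ are good.

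For a function $u$, let $U[u]$ be the step function of $x$ equal to $\mu_zu$ on cells outside the patch. On a cell of the patch, give it the value at a nearest cell of the same block outside the patch. By (4.1), on every cell of $Z^+$,
$$\|(\hat\chi-\chi_z)u\|_z\le CL^{-1}\|\nabla\chi\|_\infty\big(\|u\|_z+|U[u](z/L)|\big).\tag{4.7}$$
We write $[u]_A^2=L^{2-d}\sum_{z\subset A}\|u\|_z^2$. Functions of $x$ are integrated in $x$, so that blocks have volume one and boxes have volume $|B|=(\ell/L)^d$.

**Corrected functions.** For smooth $V$ put
$$V^\sharp=\hat V+\sum_B\phi_{B,\xi_B},\qquad \xi_B=L^{-1}\nabla V(x_B).$$
Here $x_B$ is the centre of $B$, and the sum is over regular boxes contained in a single block. On the cells of such a box, (4.1) gives
$$\|\hat V-P_{\xi_B}\|_z\le C\ell L^{-2}\|V\|_{C^2}.\tag{4.8}$$
For every box, $[V^\sharp]_{B\cap Z^+}^2\le C\|V\|_{C^1}^2|B|$. Together with (4.2) and (T3), this shows that, as $L\to\infty$, on every block $Z'\subset Z^+$,
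$$U[V^\sharp]\to V\text{ in }L^2,\qquad [V^\sharp]_{Z'}^2\le\bar a\int_{Z'}|\nabla V|^2+o(1).\tag{4.9}$$
The inequality is proved box by box, so it also holds with a continuous non-negative weight.

**Labellings.** Larger holes and electrodes are encoded by labelling each cell of a cube $A$ as *free*, *void* or *grounded*. An *admissible* function is a function on the free cells with zero trace on faces shared with grounded cells. We extend it by zero to grounded cells, and omit void cells from all sums and integrals.

An admissible $u$ is *harmonic in $A$* if it minimises $\mathcal E_A$ among admissible functions with the same trace on $\partial A$. In that case $\mathcal E_z(u)=s\|u\|_z^2$. Moreover $\sum_z\langle u,w\rangle_z=0$ for admissible $w$ with zero trace on $\partial A$.

In the next lemma and its applications we consider a sequence $L\to\infty$. Each term has its own $k,t,j,p$, a frame satisfying (4.5), and a realisation in which $Z$ is typical. We may assume that $\bar a$ converges, and denote the limit by $\bar a$ too. The labelling of $Z^+$ is constant on blocks and the same for all terms. Let $\mathcal H$ consist of the functions in $H(\text{union of non-void blocks})$ which vanish on grounded blocks.

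**Lemma 4.3.** *Let $u$ be admissible with $[u]_{Z^+}$ bounded.*

*(a) After subtracting a constant on each component of non-void blocks containing no grounded block, and passing to a subsequence, $U[u]\to U$ in $L^2$ with $U\in\mathcal H$. Whenever $U[u]\to U$, every free block $Z'$ satisfies*
$$\liminf[u]_{Z'}^2\ge\bar a\int_{Z'}|\nabla U|^2.$$

*(b) If $u$ is also harmonic in $Z^+$, then for $0\le\chi\in C_c^\infty(\operatorname{int}Z^+)$,*
$$\limsup L^{2-d}\sum_z\chi_z\|u\|_z^2\le\bar a\int\chi|\nabla U|^2 .$$

*Proof.* (a) Consider one non-void block, or two sharing a face. Since $d\ge2$ and the patch is a bounded rectangle, nearby cells there outside the patch are joined by a path of bounded length avoiding it. By (G2), the discrete Dirichlet integral of $U[u]$ is therefore at most $C[u]^2_{Z^+}$. This gives the compactness.

The field equal to $LD_Bu$ on the regular boxes in $Z'$, and to zero elsewhere, converges weakly to $\nabla U$. Indeed, it averages the difference quotients, omitting a vanishing fraction of them. The lower bound now follows from (4.3).

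(b) Let $V$ be smooth on $\mathbb R^d$ and vanish near the grounded blocks. Then $\hat\chi(u-V^\sharp)$ is an admissible test function. By (4.7),
$$L^{2-d}\sum_z\chi_z\langle u,u-V^\sharp\rangle_z\le C_\chi[u]_{Z^+}\big(L^{-1}[u-V^\sharp]_{Z^+}+\|U[u-V^\sharp]\|_2\big).$$
Since $2\langle u,u-v\rangle\ge\|u\|^2-\|v\|^2$, (4.9) bounds the upper limit in (b) by $\bar a\int\chi|\nabla V|^2+C_\chi\|U-V\|_2$.

It remains to note that such $V$ are dense in $\mathcal H$. Truncate a function, and multiply it by a logarithmic cut-off vanishing near the $(d-2)$-dimensional skeleton of the blocks, which has zero capacity. A partition of unity then reduces the approximation to half-spaces with Dirichlet or Neumann conditions. ∎

The constant $\Lambda$ has disappeared from the limiting inequalities. This allows us to close the induction.

**Proposition 4.4.** *If $\Lambda=\Lambda(d)$ and then $L$ are large enough, there is a frame satisfying (4.5) at every level.*

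*Proof.* Fix a smooth partition of unity by lattice translates of a non-negative function supported in $[-1,1]^d$ and having the symmetries of the cube.

At level $0$, use this partition and $s=1$. Let $\mu_z$ be the mean over $\partial z$ if the data of $z$ contain no mark, and $0$ otherwise. If the data in $z^+$ contain no mark, then $z$ is good by Poincaré's inequality. Hence $\mathbb P(z\text{ is bad})\le(3N)^d\delta^2\le\delta$.

Given a frame at level $k$, put $s'=\bar aL^{d-2}s$. For a block $Y$, put $\psi_Y=\hat\chi$, where $\chi$ is the member of the partition centred at $Y$. Let $\mu_Zu$ be the average of $\mu_z(u^Z)$ over those cells $z\subset Z$ which are at distance at least $10$ from the complement of $Z$ and have no bad cell within distance $5$. Put $\mu_Z=0$ if there is no such cell or if $Z$ contains a new hole. This is a frame at level $k+1$.

By (4.6), it suffices to prove that typical blocks are good for large $L$. For such a block $\mu_Z1=1$, and
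$$\bar a\|u\|_Z^2=[u^Z]_Z^2=\min\{[w]_Z^2:w=u\text{ on }\partial Z\}.$$
In (G1) and (G2) we may replace $u$ by $u^{Z'}$ in each block $Z'$ involved. We argue by contradiction along a sequence $L\to\infty$.

Suppose that $\|u\|_Z+\|u\|_{Z'}\le1$ and $|\mu_Zu-\mu_{Z'}u|>\Lambda$. Label $Z,Z'$ free and the other blocks void. Lemma 4.3(a) gives $U\in H(Z\cup Z')$ with $\|\nabla U\|_2\le1$ and $|\int_ZU-\int_{Z'}U|\ge\Lambda$. This is impossible for $\Lambda>C_d$, which proves (G2).

Next suppose that $\|u\|_Z+|\mu_Zu|\le1$ and $\|\hat\chi u\|_Z>\Lambda$, with $\chi$ in the partition. Label only $Z$ free. Along a subsequence, $U[u]\to U$ with $\|U\|_{H^1(Z)}\le C_d$. For smooth $V$, the function
$$w=\hat\chi(u-V^\sharp)+(\chi V)^\sharp+\big(\hat\chi\hat V-\widehat{\chi V}\big)$$
has the same trace on $\partial Z$ as $\hat\chi u$. On a cell $z$, the last term equals
$$(\hat\chi-\chi_z)(\hat V-V_z)-\big((\chi-\chi_z)(V-V_z)\big)^{\wedge}.$$
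This vanishes on the patch, and has seminorm $O(L^{-2})$ elsewhere by (4.1). Hence (4.7) and (4.9) give
$$\limsup[w]_Z\le\bar a^{1/2}\big(1+C_d\|V\|_{H^1(Z)}\big)+C\|U-V\|_{L^2(Z)}.$$
Letting $V\to U$ in $H^1(Z)$ gives $\limsup\|\hat\chi u\|_Z\le C_d$. This is impossible for $\Lambda>C_d$, which proves (G1). ∎

The same compactness yields a two-scale expansion which is uniform over all labellings.

**Lemma 4.5.** *For every $\epsilon>0$ there is $K$ such that the following holds when $L\ge K$. Let $Z$ be typical and free, and let $u$ be harmonic in $Z^+$ for some labelling of the blocks, with $[u]_{Z^+}=1$. Then there is $V$ with $\|V\|_{C^2}\le K$ such that*
$$[u-V^\sharp]_Z\le\epsilon,\qquad\Big|[u]_Z^2-\bar a\int_Z|\nabla V|^2\Big|\le\epsilon,\tag{4.10}$$
$$[u]_\Sigma^2\le\epsilon.\tag{4.11}$$
*Here $\Sigma$ is the union of $z^+$ over the cells $z\subset Z$ touching $\partial Z$.*

*Proof.* Take counterexamples with $K\to\infty$ and apply Lemma 4.3. Choosing $\chi$ close to the indicators of $Z$ and of $\partial Z$, we find that $[u]_Z^2\to\bar a\int_Z|\nabla U|^2$ and $[u]_\Sigma\to0$.

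Fix a smooth $V$. Apply (4.9) to $V^\sharp$ and Lemma 4.3(a) to $u+V^\sharp$ on $Z$. Then
$$[u-V^\sharp]_Z^2=2[u]_Z^2+2[V^\sharp]_Z^2-[u+V^\sharp]_Z^2\le\bar a\int_Z|\nabla(U-V)|^2+o(1).$$
Taking $V$ close to $U$ gives a contradiction. ∎

### 4.4 Equidistribution of energy

For a $k$-cell $z$ and $\theta\in\mathbb R$, let $W_z(\theta)$ be the least number such that
$$\Big|\int_z(\mathbf 1_S-\theta)\,a_k|\nabla u|^2\Big|\le W_z(\theta)\,\mathcal E_{z^+}(u)\tag{4.12}$$
for all labellings of $z^+$ with $z$ free and all $u$ harmonic in $z^+$. It depends only on the data in $z^+$, and is $1$-Lipschitz in $\theta$. For random variables, $\|\cdot\|_q$ denotes the norm of $L^q(\Omega)$.

**Proposition 4.6.** *If $L$ is large enough, there are deterministic numbers $\theta_j(t)$ such that, for all $k$ and all $k$-cells $z$,*
$$\|W_z(\theta_j(t))\|_q\le C2^{-k},\qquad|\theta_j(t)|\le C(1-p)^{1/q},\qquad|\theta_j(t)-\theta_\infty(t)|\le C2^{-j/h}.$$

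*Proof.* We shall prove that for every $k$ and $\theta$ there is $\theta'$ such that, with $W_z=W_z(\theta)$ and $w=\|W_z\|_q$,
$$|\theta'-\theta|\le Cw,\qquad\|W_Z(\theta')\|_q\le w/2.\tag{4.13}$$

This suffices. Start at level $0$ with $\theta=0$. There $W_z\le1$, and $W_z=0$ unless the data of $z$ contain a mark. As $L^{d/q}\le2$ for large $L$, we have $w\le2(1-p)^{1/q}$. Iterate (4.13), and let $\theta_j(t)$ be the limit of the constants. The first two bounds follow. The third holds because the constructions for $j$ and for $\infty$ can be taken identical up to level $\lfloor j/h\rfloor$.

*Step 1: the choice of $\theta'$.* For a function $u$ on $z^+$ put
$$R_z(u)=s^{-1}\int_z(\mathbf 1_S-\theta)\,a_k|\nabla u^{z^+}|^2.$$
This quadratic form satisfies
$$|R_z(u)|\le W_z\sum_{y\subset z^+}\|u\|_y^2,\tag{4.14}$$
and hence also the corresponding bilinear bound.

If all $3^d$ boxes $B'$ meeting a box $B$ are regular, define a symmetric matrix $T_B$ by
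$$\xi\cdot T_B\xi=\ell^{-d}\sum_{z\subset B}R_z\Big(P_\xi+\sum_{B'}\phi_{B',\xi}\Big).$$
Otherwise put $T_B=0$. By (4.2), $|T_B|\le C\max_{z\subset B}W_z$.

Let $W^*=\max_{z\subset Z}W_z$. Then $\|W^*\|_q\le L^{d/q}w\le2w$, and likewise $\|T_B\|_q\le Cw$. By symmetry, $\mathbb ET_B$ is a scalar $\tau$ independent of $B$, with $|\tau|\le Cw$. We set $\theta'=\theta+\tau/\bar a$.

*Step 2: atypical blocks.* A labelling of blocks induces a labelling of cells, in which the new holes in free blocks are void. A function harmonic in $Z^+$ is then harmonic in each $z^+$ with $z\subset Z$. Summing (4.12) gives, in every realisation,
$$W_Z(\theta')\le C(W^*+|\tau|).$$
By the conditional estimate in (4.6),
$$\mathbb E\big[(W^*)^q\mathbf 1_{\rm atypical}\big]\le\sum_{z\subset Z}\mathbb E\big[W_z^q\mathbf 1_{\rm atypical}\big]\le CL^{2d}\delta\,w^q.$$
Since $\delta^{1/q}=e^{-L^{1/4}}$, we obtain $\|W_Z(\theta')\mathbf 1_{\rm atypical}\|_q=o(1)w$ as $L\to\infty$.

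*Step 3: typical blocks.* Fix $\epsilon\in(0,1)$, and let $u,V,K$ be as in Lemma 4.5. We must bound
$$\Delta=\mathcal E_{Z^+}(u)^{-1}\int_Z(\mathbf 1_S-\theta')\,a_k|\nabla u|^2.$$
Below, $o(1)$ is deterministic and refers to $L\to\infty$ with $K$ fixed.

Use (4.12) and (4.11) on the cells touching $\partial Z$, and (4.14) and (4.10) on the others. This gives
$$\Delta=L^{2-d}\sum_{z^+\subset Z}R_z(V^\sharp)-\tau\int_Z|\nabla V|^2+O(\epsilon)(W^*+|\tau|),$$
with an implied constant independent of $K$.

Let $\mathcal B$ be the set of boxes all of whose neighbours lie in $Z$. Suppose that $B\in\mathcal B$ and its neighbours are regular. By (4.8) and (4.2), the function $V^\sharp-P_{\xi_B}-\sum_{B'}\phi_{B',\xi_B}$ has root mean square seminorm at most $CK\ell L^{-2}$ on these boxes. The boxes not of this kind fill a vanishing fraction of $Z$. Hence, by (4.14),
$$\Delta=\sum_{B\in\mathcal B}|B|\,\nabla V(x_B)\cdot(T_B-\tau)\nabla V(x_B)+\big(O(\epsilon)+o(1)\big)(W^*+|\tau|).$$

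Split $\mathcal B$ into at most $CL^{d/2}$ groups $\mathcal G$, each of diameter at most $C\sqrt L$ cells. On each group, $\nabla V$ oscillates by at most $CKL^{-1/2}$. Taking the supremum over $u$ and the labellings, we find that on the typical event
$$W_Z(\theta')\le(C\epsilon+o(1))(W^*+|\tau|)+CK^2\sum_{\mathcal G}\Big|\sum_{B\in\mathcal G}|B|(T_B-\tau)\Big|.$$

The matrix $T_B$ depends only on the data in the $5^d$ boxes around $B$. So the $T_B$ split into $5^d$ independent families. For independent centred variables, the Marcinkiewicz–Zygmund inequality gives $\|\sum X_i\|_q\le C\sqrt q\,(\sum\|X_i\|_q^2)^{1/2}$. The last sum therefore has $L^q$ norm at most
$$C\sqrt q\,(\ell/\sqrt L)^{d/2}w=o(1)w.$$
With Step 2, we obtain $\|W_Z(\theta')\|_q\le(C\epsilon+o(1))w$. Choosing $\epsilon$ small and then $L$ large proves (4.13). ∎

### 4.5 Adding one generation

Fix $L$ so large that the results above hold and $L^{2d/q}\le4/3$. From now on, constants may also depend on $N,D,E$, but not on $p$. We first show that the share of energy in the soft holes is integrable against $dt/t$.

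**Lemma 4.7.** *The function $\theta_j$ is continuous on $(0,1]$, and $|\theta_j(t)|\le Ct^\gamma$ for some $\gamma=\gamma(d,N)>0$.*

*Proof.* Take four consecutive $k$-cells $z_0,\dots,z_3$ in a row. Let $G_t$ be the conductance of $z_1\cup z_2$, with coefficient $a_k$, between the electrodes $z_0$ and $z_3$.

For $t>0$, the function $G_t$ is smooth, and $t\partial_tG_t$ is the energy of the minimiser $u$ in $S$. For suitable labellings, $u$ is harmonic in $z_1^+$ and $1-u$ is harmonic in $z_2^+$. Thus
$$|t\partial_tG_t-\theta_j(t)G_t|\le\big(W_{z_1}(\theta_j(t))+W_{z_2}(\theta_j(t))\big)G_t.$$

If the four cells are good for $t=0$, then (G2) shows that $G_0>0$. This event therefore has probability at least $1/2$, and
$$\big|\theta_j(t)-\mathbb E[\,t\partial_t\log G_t\mid G_0>0\,]\big|\le C2^{-k}.$$
So $\theta_j$ is a uniform limit of continuous functions.

The energy of $u$ outside $S$ is at least $G_0$, whence $0\le t\partial_tG_t\le G_t-G_0$. Lemma A.1 now gives $|\theta_j(t)|\le C2^{-k}+CL^{Ck}t^{1/8}$. Take $k$ to be the integer part of a small multiple of $\log(1/t)$. ∎

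Define
$$\rho_j=\exp\Big(-\int_0^1\theta_j(t)\frac{dt}t\Big),\qquad\tilde\sigma_n=\rho_0\rho_1\cdots\rho_{n-1}.$$
Choose $\beta\in(0,1/12]$ with $(2/3)^{1/(2h)}\le N^{-3\beta}$. Proposition 4.6 and Lemma 4.7 give
$$|\log\rho_j-\log\rho_\infty|\le C\int_0^1\min\{2^{-j/h},t^\gamma\}\frac{dt}t\le CN^{-\beta j}.\tag{4.15}$$
They also show that $\sup_j\int_0^1|\theta_j|\,dt/t\to0$ as $p\to1$. We choose $p_0\ge1-\delta^2$ so that $\rho_j\ge N^{-\beta}$ for all $j$ and all $p\ge p_0$.

*Proof of Theorem 3.2.* We shall show that, with $j=n-i$,
$$\|F_{i,n+1}-\rho_jF_{i,n}\|_{L^2(\Omega)}\le CN^{-2\beta n}.\tag{4.16}$$
We may assume $n\ge2i_0$, since all the energies are at most $|D|$.

Let $a^t$ equal $1$ on $\mathcal M_{i,n+1}$, $t$ on $S=\mathcal M_{i,n}\setminus\mathcal M_{i,n+1}$, and $0$ elsewhere. Let $F^t$ be the corresponding minimal energy, and $e=g+\nabla v$ the minimising field. Then $F^1=F_{i,n}$, $F^0=F_{i,n+1}$, and for $t>0$,
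$$t\partial_tF^t=\int_{D\cap S}a^t|e|^2.$$

Dilation by $N^n$ places us in the setting of Section 4.1. Take $k=\lfloor n/(2h)\rfloor$. In the original units, the $k$-cells have side $r\le N^{-n/2}$. Label the cells of $E$ grounded. Label free the cells of $D$ contained in no hole of generation $i+1,\dots,n$, and label all others void. On free cells, $a^t=a_k$.

For a free cell $z$ with centre $x_z$, put $u_z=v+g(x_z)\cdot x$ if $z^+$ has no grounded cell, and $u_z=v$ otherwise. Let $\tilde u_z$ be harmonic in $z^+$ with the trace of $u_z$. Both $e$ and $\nabla\tilde u_z$ are orthogonal to $\nabla(u_z-\tilde u_z)$ in $L^2(a^t\,dx)$. Hence
$$\sum_z\int_{z^+}a^t|e-\nabla\tilde u_z|^2\le\sum_z\int_{z^+}a^t|e-\nabla u_z|^2\le Cr.$$
In the last step we used that $g$ is Lipschitz and that the cells next to $E$ have total volume at most $Cr$.

Apply (4.12) to each $\tilde u_z$ and sum. We obtain
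$$|t\partial_tF^t-\theta_j(t)F^t|\le C\Big(\max_{z\subset D}W_z(\theta_j(t))+\sqrt r\Big).$$
There are at most $CL^{2dk}$ cells in $D$. By Proposition 4.6,
$$\Big\|\max_{z\subset D}W_z(\theta_j(t))\Big\|_q\le CL^{2dk/q}2^{-k}\le C(2/3)^k\le CN^{-3\beta n}.\tag{4.17}$$

By Lemma A.1, there is $b=b(d)$ such that $t_n=N^{-bn}$ satisfies $F^{t_n}-F^0\le CN^{-n}$. Increasing $b$, we may also assume $t_n^\gamma\le N^{-n}$. Put $\Theta(t)=\exp\int_t^1\theta_j(t')\,dt'/t'$. Integrating the derivative of $\Theta(t)F^t$ over $[t_n,1]$ gives
$$\|F^1-\Theta(t_n)F^{t_n}\|_{L^2(\Omega)}\le CnN^{-3\beta n}.$$
Since $|\Theta(t_n)-1/\rho_j|\le CN^{-n}$, estimate (4.16) follows.

Divide (4.16) by $\tilde\sigma_{j+1}\ge N^{-\beta(n+1)}$. This proves the asserted estimate for energies, with $\tilde\sigma$ in place of $\sigma$. For the unit condenser $F_{i,i}=1$, so summation gives
$$\|F_{i,i+n}/\tilde\sigma_n-1\|_{L^2(\Omega)}\le CN^{-\beta i}.$$
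Thus the limit defining $\sigma_n$ exists and equals $\tilde\sigma_n$.

Finally, $\int J_{i,n}(g)\cdot g'$ is the polarisation of the quadratic form $F_{i,n}$. Take $g'=e_l\cos(\xi\cdot x)$ and $g'=e_l\sin(\xi\cdot x)$. The Fourier transform of $\hat J_{i,n+1}-\hat J_{i,n}$ at $\xi$ then has $L^2(\Omega)$ norm at most $C(1+|\xi|)N^{-\beta n}$. Squaring and integrating against $(1+|\xi|^2)^{-d-1}$ completes the proof. ∎

*Proof of Theorem 3.1.* Since $\sigma_n=\rho_0\cdots\rho_{n-1}$, (4.15) gives
$$\sigma_n=c_*\rho_\infty^n\big(1+O(N^{-\beta n})\big).$$
This is the asserted formula, with $m=\log\rho_\infty/\log p$.

To bound $m$, let $u$ be the potential of the unit condenser in $\mathcal M_{i,n}$. For each cube $y\subset D\cap\mathcal M_{i,n}$ of generation $n+1$, subtract a constant from $u|_y$. We take the electrode's value if $y$ has a face on an electrode, and the mean otherwise. Extend by even reflections to the tripled cube, and cut off. The resulting function $w_y$ vanishes on $\Gamma$ and satisfies
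$$\nabla w_y=\nabla u\ \text{ on }y,\qquad\int|\nabla w_y|^2\le C_d\int_y|\nabla u|^2.$$

Let $\omega_y$ be the indicator that $y$ is not a hole. Using $u-\tau\sum_y(\omega_y-p)w_y$ as a competitor, we get
$$\mathbb E[F_{i,n+1}\mid\mathcal M_{i,n}]\le\big(p-(2\tau-C_d\tau^2)p(1-p)\big)F_{i,n}.$$
Take $\tau=1/C_d$, and let $i\to\infty$ with $j=n-i$ fixed. As $p\ge1/2$,
$$\rho_j\le p\big(1-(1-p)/C_d\big)\le p^{1+1/(2C_d)}.$$
Hence $m\ge1+1/(2C_d)$. ∎

*Proof of Theorem 3.4.* Connection is clearly necessary. For the converse, use the notation of the proof of Theorem 3.2 with $i=0$.

For large $n$, each $z^+$ meets at most one electrode. So either the potential $u$ or $1-u$ is harmonic in $z^+$, and no approximation is needed. On the event $F^0>0$ we obtain
$$|t\partial_t\log F^t-\theta_n(t)|\le3^d\max_{z\subset D}W_z(\theta_n(t)).$$
On the same event, $F^0\ge cN^{-Cn}$ by Lemma A.1. After increasing $b$, we therefore have $0\le\log(F^{t_n}/F^0)\le CN^{-n}$. Integration and (4.17) give
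$$\mathbb E\Big[\big|\log(\hat F_{0,n+1}/\hat F_{0,n})\big|\,;\ F_{0,n+1}>0\Big]\le CN^{-2\beta n}.$$
This is summable. So $\log\hat F_{0,n}$ has a finite limit almost surely on the event that all $F_{0,n}$ are positive.

If $D$ connects the electrodes, Corollary 3.3(b) shows that $\hat F_{i,\infty}>0$ with positive probability for large $i$. Independently, and with positive probability, no hole of generation at most $i$ meets $D$. So connection for all $n$ has positive probability. Its probability is less than one, because holes of generation one may cover $D$. ∎

## Appendix A. Weakly conducting holes

The following crude estimate allows for cubes which touch only along edges.

**Lemma A.1.** *Let $A_0\subset A_1$ be unions of at most $M$ unit grid cubes, let $\Gamma\subset\partial A_1$ be a union of unit faces, and let $|g|\le1$. Let $\Phi_t$ be the minimum of*
$$\int_{A_0}|g+\nabla v|^2+t\int_{A_1\setminus A_0}|g+\nabla v|^2$$
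*over functions vanishing on $\Gamma$, taken in $H(A_1)$ for $0<t\le1$ and in $H(A_0)$ for $t=0$. Then*
$$0\le\Phi_t-\Phi_0\le CM^Ct^{1/8},\qquad C=C(d).$$
*Moreover, a condenser made of at most $M$ unit cubes has conductance either $0$ or at least $c(d)/M$.*

*Proof.* If the electrodes are connected, take a simple chain of cubes joining them. Poincaré's inequality gives $1\le C\sum\|\nabla u\|_{L^2(\text{cube})}$ along the chain. This proves the last assertion.

The inequality $\Phi_0\le\Phi_t$ is clear. Let $v$ be a minimiser for $t=0$, with mean zero on each component not attached to $\Gamma$. Chaining Poincaré inequalities gives $\|v\|_{H^1}\le CM^C$. Let $v'$ be the truncation of $v$ at $\pm t^{-1/8}$. Then $|\{v\ne v'\}|\le CM^Ct^{1/4}$.

Let $\varrho\le1$ be the Euclidean distance to the $(d-2)$-dimensional skeleton of the grid, and put $\zeta=\varrho^{\sqrt t}$. On each cube,
$$\int\big(|\nabla\zeta|^2+(1-\zeta)^2\big)\le C\sqrt t,\qquad\int\zeta^2\varrho^{-2}\le C/\sqrt t.$$
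Put $\tilde v=\zeta v'$ on $A_0$. With $\vartheta=\zeta\mathbf 1_{v=v'}\in[0,1]$,
$$g+\nabla\tilde v=\vartheta(g+\nabla v)+(1-\vartheta)g+v'\nabla\zeta.$$
The last two terms have $L^2$ norm at most $CM^Ct^{1/8}$. So $\tilde v$ has energy at most $\Phi_0+CM^Ct^{1/8}$ in $A_0$.

Now consider a cube of $A_1\setminus A_0$. For each face $f$ which it shares with $A_0$, reflect $\tilde v$ across $f$ and multiply by $(1-2\operatorname{dist}(\cdot,f)/\varrho)_+$. This factor equals $1$ on $f$, vanishes on the other faces, and has gradient at most $C/\varrho$. Summing over such faces extends $\tilde v$ to an element of $H(A_1)$ which vanishes on $\Gamma$. Its energy in $A_1\setminus A_0$ is at most
$$CM^C\,t\,(1+t^{-1/4}t^{-1/2})\le CM^Ct^{1/4}.$$
Adding the two contributions proves the lemma. ∎
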